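\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bfC}{{\mathbb C}}
\newcommand{\bfP}{{\mathbb P}}
\newcommand{\bfQ}{{\mathbb Q}}
\newcommand{\bfR}{{\mathbb R}}
\newcommand{\bfZ}{{\mathbb Z}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{K\"ahler-Ricci flows with surgery and the termination of flips}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every minimal model program terminates, in any dimension, if it starts from
a variety of general type, from a resolution of a K\"ahler cone or of any other singularity,
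or more generally from a klt pair with big boundary. It follows that on a manifold of general type the
number of surgeries of the K\"ahler-Ricci flow is bounded independently of the metrics, even if a new
metric is chosen after each surgery. The proof combines a lower bound for the Gaussian densities of the
singularities with a finite arrangement of hyperplanes which separates the ample cones of the models.
\end{abstract}

\keywords{K\"ahler-Ricci flow, Gaussian density, minimal model program, termination of flips}

\subjclass[2020]{Primary 14E30, Secondary 53E30, 53C25}

\maketitle

\section{Introduction}

A K\"ahler-Ricci flow which becomes singular in finite time can often be continued on a different variety.
The basic examples are self-similar. Feldman, Ilmanen and Knopf \cite{FIK} joined a shrinking soliton on a
negative line bundle over a projective space to an expanding soliton of Cao \cite{Cao} on the cone obtained by
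collapsing the zero section. Futaki and Wang \cite{FW} did the same for cones over more general Sasaki-Einstein manifolds.
For projective varieties, Song and Tian \cite{ST} showed that the flow can be continued through the divisorial contractions
and flips of the minimal model program, which thus play the role of surgeries.
Recent work on the geometry near a singular time can be found in \cite{SZ}, \cite{JS}, \cite{LZ} and \cite{CHL}.

Futaki and Wang asked whether Perelman's monotonicity survives the passage through a singularity, and drew attention to the
Gaussian density. In Perelman's work \cite{Pe1}, \cite{Pe2} monotonicity gives noncollapsing,
and noncollapsing is needed to keep the surgeries from accumulating. Our subject is the last link of this chain in the K\"ahler case:
do the surgeries stop? If one is free to choose a new metric after each surgery, this is exactly
the termination conjecture for flips (Proposition \ref{dictionary}). We prove it in all dimensions for varieties of general type
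and for resolutions of cones. The argument follows the same order, from monotonicity to noncollapsing to finiteness, but it is algebraic.
The monotone quantity is the log discrepancy, and Perelman's functional itself is not used.

Termination is known in dimension three \cite{Sh85}, \cite{Ka92} and for large classes of fourfolds \cite{KMM}, \cite{AHK};
the recent preprint \cite{OAI} treats flips of compact K\"ahler fourfolds with no positivity hypothesis.
Han, Liu and Zhuang \cite{HLZ} proved it for fivefolds of general type.
In arbitrary dimension Birkar, Cascini, Hacon and McKernan \cite{BCHM} proved termination for pairs with big boundary when the
extremal rays are chosen by scaling, which is the choice made by a single uninterrupted flow.
For arbitrary choices there are reductions to conjectures on minimal log discrepancies \cite{Sh04} and
to termination in lower dimensions \cite{Bi07}.
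The closest work to ours is that of Han, Qi and Zhuang \cite{HQZ}. They bounded the local volumes from below along any
minimal model program of general type, and used theorems of Xu and Zhuang \cite{XZ21}, \cite{XZ24} to bound the Cartier
indices and the minimal log discrepancies. Section 4 below is a version of their argument. What is new here is the passage from
these local bounds to termination.

Our results are the following. The terminology is recalled in section 2.

\begin{theorem}\label{main1}
Let $X \to U$ be a projective morphism of normal quasi-projective varieties over $\bfC$, and let $(X,\Delta)$ be a
$\bfQ$-factorial klt pair, where $\Delta$ is an $\bfR$-divisor. Suppose that some real linear combination of $K_X$ and $\Delta$ is big over $U$.
Then every $(K_X+\Delta)$-minimal model program over $U$ terminates. Moreover there are only finitely many such programs.
\end{theorem}

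The hypothesis holds when $K_X + \Delta$ is big and when $\Delta$ is big. It is automatic when $X \to U$ is birational, since every
divisor is then big over $U$. In particular the theorem applies to every projective resolution of the K\"ahler cone over a
compact Sasaki manifold. The line bundles of \cite{FIK} and \cite{FW} are the simplest resolutions of this kind.

\begin{theorem}\label{main2}
Let $X$ be a projective manifold of general type, or a $\bfQ$-factorial klt projective variety with $K_X$ big.
Then the K\"ahler-Ricci flows with surgery starting on $X$ have a uniformly bounded number of surgeries, and altogether they meet
only finitely many varieties. Further, there are finitely many hyperplanes in $N^1(X)$ such that, for any ample $\bfQ$-divisor $H$
outside them, the flow of Song and Tian with initial class $H$ contracts exactly one extremal ray at each singular time.
\end{theorem}

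In the language of \cite{ST} such an $H$ is a good initial divisor.
For pairs of general type the finiteness does not require the models to be reached by a minimal model program.

\begin{theorem}\label{main3}
In the situation of Theorem \ref{main1} suppose that $K_X+\Delta$ is big over $U$. Then there are only finitely many
birational contractions $X \dashrightarrow Y$ over $U$, with $Y$ $\bfQ$-factorial and projective over $U$, which do not decrease any log discrepancy of $(X,\Delta)$.
\end{theorem}

If one also requires $K_Y+\Delta_Y$ to be nef, this is a case of the finiteness of models in \cite{BCHM}.
We do not prove termination without a bigness hypothesis; Corollary \ref{unbounded} says what the method gives in that case.

Here is the idea of the proof of Theorem \ref{main1}. The varieties $X_i$ in a sequence of flips all have the same space of divisor classes.
A prime divisor $E$ over them defines a linear form on this space, namely the difference between the multiplicities along $E$ computed on
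$X_i$ and on $X_j$. If $E$ lies over a suitable point of $X_j$, this form separates the ample cone of $X_i$ from that of $X_j$.
Noncollapsing allows us to choose $E$ so that the form has bounded size and bounded denominators. Thus finitely many hyperplanes separate
all the ample cones from one another, and the sequence is finite.

The plan of the paper is this. Section 2 reviews minimal model programs and their relation to the flow.
Section 3 reviews the density of a klt singularity and states the two results of Xu and Zhuang that we need.
In section 4 we bound the densities from below. In section 5 we bound the slopes of the flipping rays, and in section 6 we
construct the separating hyperplanes. Theorems \ref{main1} and \ref{main2} are proved in section 7, and Theorem \ref{main3} in section 8.

\section{Minimal model programs and K\"ahler-Ricci flows with surgery}

We use \cite{KM} and \cite{BCHM} as general references. Varieties are normal and quasi-projective over $\bfC$ unless otherwise stated, and $n = \dim X$.
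We denote by $N^1(X/U)$ the finite dimensional real vector space of $\bfR$-Cartier divisors modulo numerical equivalence $\equiv_U$ over $U$.
A divisor is big over $U$ if it is $\bfR$-linearly equivalent over $U$ to the sum of a relatively ample divisor and an effective divisor.
This is an open condition in $N^1(X/U)$.

A {\it divisor over} $X$ is a prime divisor $E$ on a resolution $p : W \to X$, identified with its valuation $\ord_E$.
Its center on $X$ is $p(E)$. For an $\bfR$-Cartier divisor $D$ on $X$ we write $\ord_E D$ for the coefficient of $E$ in $p^*D$.
The canonical divisors of birational varieties are always defined by the same rational $n$-form.
The log discrepancy of $E$ with respect to a pair $(X,\Delta)$ is
\begin{equation}\label{logdisc}
A_{X,\Delta}(E) = 1 + \ord_E K_W - \ord_E (K_X+\Delta),
\end{equation}
and we write $A_X(E)$ when $\Delta = 0$. The pair is klt if $\Delta \ge 0$ and $A_{X,\Delta}(E) > 0$ for all $E$.

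The negativity lemma (\cite[Lemma 3.39]{KM}, \cite[Lemma 3.6.2]{BCHM}) will be used in the following form.
If $q : W \to Y$ is a projective birational morphism and $F$ is a $q$-exceptional $\bfR$-Cartier divisor with $-F$ nef over $Y$, then $F \ge 0$,
and each fiber of $q$ is either contained in $\Supp F$ or disjoint from it.

Let $(X,\Delta)$ be a $\bfQ$-factorial klt pair, projective over $U$. A {\it $(K_X+\Delta)$-minimal model program} over $U$
is a finite or infinite sequence
$$ X = X_0 \dashrightarrow X_1 \dashrightarrow X_2 \dashrightarrow \cdots $$
constructed as follows. Let $\Delta_i$ be the push-forward of $\Delta$ to $X_i$. One chooses any $(K_{X_i}+\Delta_i)$-negative extremal ray
over $U$ whose contraction $X_i \to Z_i$ is birational. If a divisor is contracted then $X_{i+1} = Z_i$, and the relative Picard number drops by one.
Otherwise $X_{i+1} \to Z_i$ is the flip, that is, the small birational morphism for which $K_{X_{i+1}}+\Delta_{i+1}$ is relatively ample. It
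exists by \cite{BCHM}, and it is not an isomorphism. All the pairs $(X_i,\Delta_i)$ are $\bfQ$-factorial and klt. To say that every program terminates
is to say that there is no infinite sequence of this kind. By \cite[Lemma 3.38]{KM} we have the monotonicity
\begin{equation}\label{monotone}
A_{X_i,\Delta_i}(E) \le A_{X_{i+1},\Delta_{i+1}}(E)
\end{equation}
for all $E$, with strict inequality for some $E$.

We also need two facts on extremal rays of a $\bfQ$-factorial klt pair $(Y,\Gamma)$ of dimension $n$ which is projective over a variety $Z$.
First, every $(K_Y+\Gamma)$-negative extremal ray over $Z$ contains a curve $C$ with
\begin{equation}\label{length}
0 < -(K_Y+\Gamma)\cdot C \le 2n
\end{equation}
(\cite{Ka91}, \cite[Theorem 3.8.1]{BCHM}). Secondly, if $\Gamma$ is big over $Z$ there are only finitely many such rays.
This is \cite[Corollary 3.8.2]{BCHM}, applied after replacing $\Gamma$ by an equivalent klt boundary which contains an ample divisor.

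Now we turn to the flow
$$ \frac{\partial \omega}{\partial t} = -\Ric(\omega). $$
Let $X$ be a $\bfQ$-factorial klt projective variety and $H$ an ample $\bfQ$-divisor. As initial metric take a positive current in the class of $H$
with bounded potentials and with volume density in $L^p$ for some $p>1$. By \cite[Theorem A.1]{ST} there is a unique weak solution in the classes $H+tK_X$, for
$$ 0 \le t < T = \sup\{ t > 0 \mid H + tK_X \text{ is nef}\,\}. $$
Suppose that $T$ is finite, that $H+TK_X$ is big, and that the morphism defined by this class contracts exactly one extremal ray.
Then by \cite[Theorem B.1]{ST} the flow continues on the divisorial contraction or on the flip. We call this passage a {\it surgery}.
At time $T$ the class is the pull-back of an ample class on the target of the contraction, and the new canonical divisor is ample over this target.
Hence the class is ample again immediately after the surgery.

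By a {\it K\"ahler-Ricci flow with surgery} we mean a succession of such flows and surgeries where, after each surgery, one may either let the flow go on
or restart it from a new initial metric in any ample rational class.

\begin{proposition}\label{dictionary}
The sequences of varieties met by K\"ahler-Ricci flows with surgery starting on $X$ are exactly the $K_X$-minimal model programs.
\end{proposition}
\begin{proof}
A curve contracted at time $T$ has degree zero for $H+TK_X$ and positive degree for $H+tK_X$ when $t$ is slightly smaller than $T$. So its ray is $K_X$-negative.
Conversely let $X \to Z$ be the birational contraction of a $K_X$-negative ray, and let $P$ be the pull-back of an ample divisor on $Z$.
For small rational $\delta>0$ the divisor $H = P - \delta K_X$ is ample. A flow with this initial class has $T = \delta$ and contracts the given ray.
Both arguments apply at every step.
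\end{proof}

The solitons of \cite{FW} illustrate (\ref{monotone}). Let $M$ be a Fano manifold with $K_M = L^{-p}$, let $X$ be the total space of $L^{-k}$, and
let $\pi : X \to Y$ be the contraction of the zero section $E$ to the apex of the cone. By adjunction $K_X = \pi^*K_Y + (p/k-1)E$, so that
$$ A_X(E) = 1, \qquad A_Y(E) = \frac pk. $$
Thus the range $0<k<p$, in which a shrinking and an expanding soliton are joined in \cite{FW}, is the range in which the log discrepancy increases.

\section{Gaussian densities of klt singularities}

Let $y$ be a closed point of an $n$-dimensional klt variety $Y$. For a divisor $E$ over $Y$ with center $y$ put
$$ \vol(E) = \lim_{j \to \infty} \frac{n!}{j^n} \dim_{\bfC} \Big( {\mathcal O}_{Y,y} \big/ \{ f \mid \ord_E f \ge j\} \Big). $$
We call
\begin{equation}\label{density}
\Theta(Y,y) = \frac 1{n^n} \inf_E A_Y(E)^n \vol(E)
\end{equation}
the {\it density} of $Y$ at $y$. The number $n^n\Theta(Y,y)$ is the local volume introduced by Li \cite{Li}. His infimum is over all real valuations
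centered at $y$, but divisorial ones suffice \cite{Liu}. One always has $\Theta(Y,y) \le 1$ \cite{LiuXu}.

The name comes from the case where $y$ is the apex of the Ricci-flat K\"ahler cone over a Sasaki-Einstein manifold $S$. By volume
minimization \cite{MSY}, \cite{LX} we then have
$$ \Theta(Y,y) = \frac{\Vol(S)}{\Vol(S^{2n-1})} = \frac 1{(4\pi)^n}\int_Y e^{-r^2/4}\, dV, $$
and this is the Gaussian density \cite{CHI} of the cone regarded as a shrinking soliton. Only the definition (\ref{density}) is used below.

A lower bound for the density has the following consequences.

\begin{theorem}[Xu-Zhuang \cite{XZ21}, \cite{XZ24}]\label{XZ}
For every $n$ and every $\theta>0$ there is a constant $a(n,\theta)$ with the following property. Let $y$ be a closed point of an $n$-dimensional klt variety $Y$ with
$\Theta(Y,y) \ge \theta$. Then
\begin{enumerate}
\item[(i)] every $\bfQ$-Cartier Weil divisor on $Y$ has Cartier index at most $1/\theta$ at $y$;
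\item[(ii)] there is a divisor $E$ over $Y$ with center $y$ and $A_Y(E) \le a(n,\theta)$.
\end{enumerate}
\end{theorem}

Part (i) comes from the finite degree formula of \cite{XZ21}: the index one cover of a divisor of index $r$ has density $r\,\Theta(Y,y)$, which cannot exceed $1$.
Part (ii) comes from the boundedness results of \cite{XZ24}, where $E$ is found among the Koll\'ar components of the singularity. See also \cite{HQZ}.

\section{Noncollapsing across the surgeries}

From now on $(X,\Delta)$ and $U$ are as in Theorem \ref{main1}. By a {\it model} of $X$ we mean a $\bfQ$-factorial variety $Y$, projective over $U$, together with
a birational contraction $X \dashrightarrow Y$ over $U$, that is, a birational map whose inverse contracts no divisor. Two models are identified if the induced map
between them is an isomorphism. We write $D_Y$ for the push-forward of a divisor $D$ on $X$. For a divisor $E$ over $X$ put
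\begin{equation}\label{ell}
\ell_{Y,E}(D) = \ord_E D - \ord_E D_Y.
\end{equation}

\begin{lemma}\label{numerical}
If $D \equiv_U 0$, then $\ell_{Y,E}(D) = 0$ for all $E$, and $D_Y \equiv_U 0$. In particular $\ell_{Y,E}$ is a linear form on $N^1(X/U)$.
\end{lemma}
\begin{proof}
Let $p : W \to X$ and $q : W \to Y$ be a common resolution. Every $p$-exceptional divisor is $q$-exceptional, so $F = p^*D - q^*D_Y$ is $q$-exceptional.
It has degree zero on every curve contracted by $q$. The negativity lemma applied to $F$ and to $-F$ gives $F=0$, and both assertions follow.
\end{proof}

By (\ref{logdisc}), for any $\bfR$-divisor $\Gamma$ on $X$ we have
\begin{equation}\label{ellK}
\ell_{Y,E}(K_X+\Gamma) = A_{Y,\Gamma_Y}(E) - A_{X,\Gamma}(E).
\end{equation}
We say that $Y$ is {\it dominated} by $(X,\Delta)$ if $\ell_{Y,E}(K_X+\Delta) \ge 0$ for all $E$. These are the models of Theorem \ref{main3}.
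By (\ref{monotone}) every variety in a $(K_X+\Delta)$-minimal model program is dominated by $(X,\Delta)$.
Both the dominated models and the minimal model programs depend only on the ray spanned by $K_X+\Delta$ in $N^1(X/U)$.
We may therefore change the boundary as in the next lemma.

\begin{lemma}\label{boundary}
There is a klt pair $(X,\Delta')$ such that $K_X+\Delta'$ is numerically a positive multiple of $K_X+\Delta$ over $U$, the divisor $\Delta'$ is big over $U$,
and the components of $\Delta'$ span $N^1(X/U)$.
\end{lemma}
\begin{proof}
Suppose that $c_1K_X + c_2\Delta$ is big. Since $\Delta \ge 0$ we may increase $c_2$ and assume $c_2>c_1$. Dividing by $c_2-c_1$ we see that
$\Delta + c(K_X+\Delta)$ is big for some $c \in \bfR$. Let $P$ be a sum of prime divisors whose classes span $N^1(X/U)$.
For small $\eta>0$ there is $G \ge 0$ with
$$ \Delta + c(K_X+\Delta) \equiv_U \eta P + G. $$
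Put $\Delta' = (1-t)\Delta + t(\eta P+G)$ with $t>0$ small. Then $(X,\Delta')$ is klt, $\Delta'$ is big and contains the components of $P$, and
$K_X+\Delta' \equiv_U (1+tc)(K_X+\Delta)$.
\end{proof}

We now bound the densities of the dominated models, following the idea of \cite{HQZ}. By Lemma \ref{boundary} we may assume that $\Delta$ is big over $U$.

Embed $X$ as a locally closed subvariety of a projective space. Let $\overline X$ be its closure, which need not be normal, let $d$ be the degree of $\overline X$, and let
$\bigoplus_m R_m$ be its homogeneous coordinate ring. Thus
\begin{equation}\label{hilbert}
\dim R_m = \frac{d}{n!}\, m^n + O(m^{n-1}).
\end{equation}
Fix a nonzero $s_1 \in R_1$ and let $H$ be its divisor on $X$. For a nonzero $s \in R_m$, $m \ge 1$, let $D_s$ be $1/m$ times the divisor of $s$ on $X$,
so that $D_s \equiv_U H$. Since $\Delta$ is big we can write
$$ \Delta \equiv_U \eta H + G, \qquad \eta>0, \quad G \ge 0. $$

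Take a projective resolution $\overline W \to \overline X$ whose restriction $p : W \to X$ is a log resolution of $(X,\Delta)$.
Write $K_W + \Delta_W = p^*(K_X+\Delta)$. Then $\Delta_W \le (1-c)\Sigma$ for some $0<c<1$ and some reduced simple normal crossing divisor $\Sigma$.
Since $A_{W,\Sigma} \ge 0$, we have for every divisor $E$ over $X$
\begin{equation}\label{klt}
A_{X,\Delta}(E) \ge cA_W(E) + (1-c)A_{W,\Sigma}(E) \ge cA_W(E).
\end{equation}
The multiplicity of an effective divisor at a point of $\overline W$ is at most its degree with respect to a fixed very ample class.
Hence the multiplicities of $p^*(\eta D_s+G)$ at all points of $W$ are bounded by a constant $c'$ independent of $m$ and $s$.
On a smooth variety an effective divisor whose multiplicities are at most $1$ is log canonical \cite[Proposition 9.5.13]{La}. Therefore
\begin{equation}\label{skoda}
\ord_E(\eta D_s+G) \le c' A_W(E).
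\end{equation}
Fix $0<t<\min(1,c/c')$, and put
$$ \Gamma_s = (1-t)\Delta + t(\eta D_s+G), \qquad \varepsilon = t\eta. $$
By (\ref{klt}) and (\ref{skoda}) all the pairs $(X,\Gamma_s)$ are klt. Also $\Gamma_s \equiv_U \Delta$ and $\Gamma_s \ge \varepsilon D_s$.

Let $Y$ be a dominated model. By (\ref{ellK}) and Lemma \ref{numerical},
$$ A_Y(E) - \ord_E (\Gamma_s)_Y = A_{X,\Gamma_s}(E) + \ell_{Y,E}(K_X+\Delta) > 0. $$
It follows that $Y$ is klt and that
\begin{equation}\label{alpha}
\ord_E (D_s)_Y \le \frac{A_Y(E)}{\varepsilon}
\end{equation}
for all $s$ and all $E$.

Suppose that the center of $E$ on $Y$ is a closed point $y$. Take $m$ such that $mH_Y$ is Cartier, and let $f$ be a local equation of $mH_Y$ at $y$.
Every prime divisor on $Y$ comes from a prime divisor on $X$. Hence, for nonzero $s \in R_m$, the rational function $fs/s_1^m$ is a local equation of the effective divisor $m(D_s)_Y$.
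So $s \mapsto fs/s_1^m$ is an injective linear map $R_m \to {\mathcal O}_{Y,y}$. By (\ref{alpha}) no nonzero element of its image has order greater than
$mA_Y(E)/\varepsilon$ along $E$. This gives
$$ \dim R_m \le \dim_{\bfC}\Big( {\mathcal O}_{Y,y} \big/ \{ g \mid \ord_E g > mA_Y(E)/\varepsilon \}\Big). $$
Letting $m \to \infty$ and using (\ref{hilbert}) we obtain $A_Y(E)^n \vol(E) \ge \varepsilon^n d$, that is,
$$ \Theta(Y,y) \ge \frac{\varepsilon^n d}{n^n}. $$
The right hand side depends neither on $Y$ nor on $y$. Together with Theorem \ref{XZ} this establishes the following.

\begin{proposition}\label{noncollapse}
There are a positive integer $N$ and a constant $a$ such that every model $Y$ dominated by $(X,\Delta)$ has the following properties.
\begin{enumerate}
\item[(i)] $ND$ is Cartier for every Weil divisor $D$ on $Y$.
\item[(ii)] Every closed point of $Y$ is the center of a divisor $E$ with $A_{Y,\Delta_Y}(E) \le A_Y(E) \le a$.
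\end{enumerate}
\end{proposition}

Since $X$ itself is a dominated model, (i) shows that
\begin{equation}\label{integral}
\ell_{Y,E}(D) \in \frac 1N \bfZ
\end{equation}
for every dominated model $Y$, every $E$ and every Weil divisor $D$ on $X$.

\section{Slopes of flipping rays}

In this section we assume, as Lemma \ref{boundary} allows, that
$$ \Delta = \sum_{k=1}^r b_kB_k, \qquad b := \min_k b_k > 0, $$
where the prime divisors $B_k$ span $N^1(X/U)$. Let $X = X_0 \dashrightarrow X_1 \dashrightarrow \cdots$ be a minimal model program consisting only of flips
$X_i \to Z_i \leftarrow X_{i+1}$. We write $D_i$ for $D_{X_i}$ and $A_i(E)$ for $A_{X_i,\Delta_i}(E)$.

For an $\bfR$-divisor $D$ on $X$ define the {\it slope} of the $i$-th flip by
$$ \lambda_i(D) = \frac{D_i\cdot C}{(K_{X_i}+\Delta_i)\cdot C}, $$
where $C$ is any curve contracted by $X_i \to Z_i$. The divisor $D_i - \lambda_i(D)(K_{X_i}+\Delta_i)$ is numerically trivial over $Z_i$.
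Apply Lemma \ref{numerical} to it, with $X_i$, $X_{i+1}$, $Z_i$ in place of $X$, $Y$, $U$. The first assertion of the lemma and (\ref{ellK}) give
\begin{equation}\label{jump}
\ord_E D_i - \ord_E D_{i+1} = \lambda_i(D)\,\big(A_{i+1}(E) - A_i(E)\big).
\end{equation}
The second assertion shows that the slope can be computed on either side of the flip:
\begin{equation}\label{twosides}
D_Y\cdot C = \lambda_i(D)\,(K_Y+\Delta_Y)\cdot C
\end{equation}
whenever $Y$ is $X_i$ or $X_{i+1}$ and $C$ is a curve contracted by $Y \to Z_i$.

Bounds for the length of extremal rays are a standard tool for perturbing a boundary (see \cite{Bi11}). Here we use them on both sides of the flip.

\begin{lemma}\label{slope}
There is a constant $\Lambda$ such that $|\lambda_i(B_k)| \le \Lambda$ for all $i$ and $k$.
\end{lemma}
\begin{proof}
Fix $i$, choose $k$ for which $|\lambda_i(B_k)|$ is largest, and put $\lambda = \lambda_i(B_k)$. We may suppose $|\lambda| \ge 2/b$.
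Let $Y = X_i$ if $\lambda<0$, and $Y = X_{i+1}$ if $\lambda>0$. For a curve $C$ contracted by $Y \to Z_i$ put
$\kappa = (K_Y+\Delta_Y)\cdot C$. By the choice of $Y$ the number $\kappa$ is nonzero and has the same sign as $\lambda$. So $(B_k)_Y\cdot C = |\lambda\kappa|$ by (\ref{twosides}).

Put $\Gamma = \Delta_Y - b_k(B_k)_Y$. The pair $(Y,\Gamma)$ is klt, and
$$ -(K_Y+\Gamma)\cdot C = b_k|\lambda\kappa| - \kappa \ge \frac b2\, |\lambda\kappa| > 0. $$
The divisor $K_Y+\Gamma$ is numerically proportional to $K_Y+\Delta_Y$ over $Z_i$, so this shows that $-(K_Y+\Gamma)$ is ample over $Z_i$.
By (\ref{length}) we can choose $C$ so that the left hand side is at most $2n$. For this curve $|\lambda\kappa| \le 4n/b$. Hence, by (\ref{twosides}) and the choice of $k$,
$$ |\kappa| \le 2n, \qquad |(B_l)_Y\cdot C| \le \frac{4n}b \quad (1 \le l \le r). $$
Then $K_Y\cdot C = \kappa - \sum_l b_l (B_l)_Y\cdot C$ is bounded as well. By Proposition \ref{noncollapse} (i) the vector
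$$ \big(K_Y\cdot C,\ (B_1)_Y\cdot C,\ \ldots,\ (B_r)_Y\cdot C\big) $$
has entries in $\frac 1N\bfZ$. So it belongs to a finite set which does not depend on $i$. This vector determines $\kappa$, and together with $k$ it determines
$\lambda = ((B_k)_Y\cdot C)/\kappa$. Thus only finitely many values of $\lambda$ with $|\lambda| \ge 2/b$ can occur.
\end{proof}

\begin{proposition}\label{finiteforms}
Let $a$ be the constant of Proposition \ref{noncollapse}. There is a finite set $\Phi$ of linear forms on $N^1(X/U)$ such that
$$ \ell_{X_j,E} - \ell_{X_i,E} \in \Phi $$
whenever $i<j$ and $A_j(E) \le a$.
\end{proposition}
\begin{proof}
Put $\phi = \ell_{X_j,E} - \ell_{X_i,E}$. Summing (\ref{jump}) gives
$$ \phi(B_k) = \sum_{m=i}^{j-1} \lambda_m(B_k)\,\big(A_{m+1}(E) - A_m(E)\big). $$
The differences $A_{m+1}(E) - A_m(E)$ are nonnegative by (\ref{monotone}), and $A_i(E)>0$. Hence by Lemma \ref{slope}
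$$ |\phi(B_k)| \le \Lambda\,\big(A_j(E) - A_i(E)\big) \le \Lambda a. $$
By (\ref{integral}) we also have $\phi(B_k) \in \frac 1N\bfZ$. Since the $B_k$ span $N^1(X/U)$, there are finitely many possibilities for $\phi$.
\end{proof}

\section{Hyperplanes separating two models}

It is well known that distinct small $\bfQ$-factorial modifications have disjoint ample cones (see \cite{Ka97}). We need to know that a separating hyperplane
can be obtained from {\it any} divisor centered at a suitable point, so that we are free to take one of small log discrepancy.

For each model $Y$ fix a Cartier divisor $L$ on $Y$ which is ample over $U$. Let
$$ h_Y \in N^1(X/U) $$
be the class of $p_*q^*L$, where $p : W \to X$ and $q : W \to Y$ is a common resolution. This divisor does not depend on $W$.

\begin{lemma}\label{separate}
Let $Y$ and $Y'$ be models of $X$. Then
\begin{equation}\label{ineq}
\ell_{Y,E}(h_Y) \ge \ell_{Y',E}(h_Y)
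\end{equation}
for every divisor $E$ over $X$. If $Y' \dashrightarrow Y$ is not a morphism, there is a closed point $y \in Y'$ such that the inequality is strict for every $E$
whose center on $Y'$ is $y$.
\end{lemma}
\begin{proof}
Choose $W$ so that there is also a morphism $q' : W \to Y'$. Every $p$-exceptional divisor is exceptional for both $q$ and $q'$. Therefore the push-forward of
$p_*q^*L$ to $Y$ is $L$, and its push-forward to $Y'$ is $L' = q'_*q^*L$. Put
$$ F = q'^*L' - q^*L. $$
By (\ref{ell}),
$$ \ell_{Y,E}(h_Y) - \ell_{Y',E}(h_Y) = \ord_E L' - \ord_E L = \ord_E F. $$
The divisor $F$ is $q'$-exceptional and $-F$ is nef over $Y'$. So $F \ge 0$ by the negativity lemma, which proves (\ref{ineq}).

If $F=0$ then $q^*L$ has degree zero on every curve contracted by $q'$. Such a curve lies over a point of $U$, and $L$ is ample over $U$, so the curve is contracted by $q$.
Thus $q$ is constant on the fibers of $q'$, which are connected. Since $Y'$ is normal, $Y' \dashrightarrow Y$ is then a morphism.

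So if $Y' \dashrightarrow Y$ is not a morphism we have $F \ne 0$. Let $y$ be a closed point of $q'(\Supp F)$. By the negativity lemma the whole fiber $q'^{-1}(y)$ lies in $\Supp F$.
If $E$ has center $y$ on $Y'$, its center on $W$ lies in this fiber, and therefore $\ord_E F>0$.
\end{proof}

\section{Termination and the number of surgeries}

\begin{proof}[Proof of Theorem \ref{main1}]
By Lemma \ref{boundary} we may assume that $\Delta$ is big over $U$. Then $\Delta_Y$ is big over $U$ for every model $Y$.

Suppose that there is an infinite minimal model program $X_0 \dashrightarrow X_1 \dashrightarrow \cdots$.
A divisorial contraction lowers the relative Picard number and a flip preserves it. After discarding finitely many steps and renaming,
we may thus assume that all steps are flips. Applying Lemma \ref{boundary} again we are in the situation of section 5.
Let $\Phi$ be the finite set of Proposition \ref{finiteforms}, write $h_i = h_{X_i}$, and put
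$$ \Phi_i = \{ \phi \in \Phi \mid \phi(h_i) < 0 \}. $$
We claim that $\Phi_i \ne \Phi_j$ whenever $i<j$.

The map $X_j \dashrightarrow X_i$ is not a morphism. For otherwise it would be a small projective birational morphism onto a $\bfQ$-factorial variety, hence an isomorphism,
and then $A_i = A_j$, contrary to (\ref{monotone}). Let $y \in X_j$ be the point given by Lemma \ref{separate} for $Y = X_i$ and $Y' = X_j$.
By Proposition \ref{noncollapse} (ii) there is a divisor $E$ with center $y$ and $A_j(E) \le a$. By Proposition \ref{finiteforms} the form
$$ \phi = \ell_{X_j,E} - \ell_{X_i,E} $$
belongs to $\Phi$. The strict inequality in Lemma \ref{separate} says that $\phi(h_i)<0$. The inequality (\ref{ineq}) for $Y = X_j$ and $Y' = X_i$ says that
$\phi(h_j) \ge 0$. So $\phi$ lies in $\Phi_i$ and not in $\Phi_j$, and the claim is proved.

A finite set has only finitely many subsets, so we have a contradiction. Hence every minimal model program terminates.

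The finite programs starting from $X$ form a rooted tree, in which the children of a program are its extensions by one step. A step is determined by
its extremal ray. Since the boundaries are big, each variety has only finitely many negative extremal rays, and so each vertex has finitely many children.
We have just seen that there is no infinite branch. By K\"onig's lemma the tree is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The first assertion follows from Proposition \ref{dictionary} and Theorem \ref{main1}, with $\Delta=0$ and $U$ a point.

Let $Y$ be one of the finitely many models which occur, and let $C$ and $C'$ be curves spanning two distinct $K_Y$-negative extremal rays. The equation
\begin{equation}\label{wall}
\frac{H_Y\cdot C}{K_Y\cdot C} = \frac{H_Y\cdot C'}{K_Y\cdot C'}
\end{equation}
is linear in $H \in N^1(X)$. It is nontrivial, because $N^1(X) \to N^1(Y)$ is surjective and the rays are distinct. There are finitely many such rays on each $Y$,
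so we obtain finitely many hyperplanes. Let $H$ be an ample $\bfQ$-divisor outside them.

Suppose inductively that the flow has reached $Y$ through surgeries, and that it next becomes singular at time $T$. The class $H_Y+TK_Y$ is nef and big, and $H_Y+tK_Y$ is ample
for $t$ slightly smaller than $T$. Hence the face of the cone of curves on which $H_Y+TK_Y$ vanishes is $K_Y$-negative. By the cone theorem it is spanned by $K_Y$-negative extremal rays.
If it contained two of them, both sides of (\ref{wall}) would equal $-T$, which is excluded. So exactly one ray is contracted.
\end{proof}

For a pair with no bigness hypothesis we obtain the following restriction on a possible infinite sequence.

\begin{corollary}\label{unbounded}
Let $(X,\Delta)$ be any $\bfQ$-factorial klt pair, projective over $U$, and let $H$ be big over $U$. In an infinite sequence of $(K_X+\Delta)$-flips over $U$ with flipping curves $C_i$, the ratios
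$$ \frac{H_i\cdot C_i}{-(K_{X_i}+\Delta_i)\cdot C_i} $$
are not bounded from above.
\end{corollary}
\begin{proof}
We may assume $H \ge 0$. If the ratios were bounded from above then, for small $\delta>0$, the pair $(X,\Delta+\delta H)$ would be klt and every $C_i$ would be negative for it.
By (\ref{twosides}) the sequence would then be a $(K_X+\Delta+\delta H)$-minimal model program. The boundary $\Delta+\delta H$ is big, so this contradicts Theorem \ref{main1}.
\end{proof}

\section{Models dominated by a pair of general type}

When $K_X+\Delta$ is big, the forms $\ell_{Y,E}$ can be bounded directly, without passing from one flip to the next. This also gives a second proof of termination
in this case, which does not use section 5.

\begin{lemma}\label{interior}
Suppose that $K_X+\Delta$ is big over $U$, and let $P$ be a divisor on $X$. There is a constant $c$ such that
$$ |\ell_{Y,E}(P)| \le c\,A_{X,\Delta}(E) $$
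for every model $Y$ dominated by $(X,\Delta)$ and every divisor $E$ over $X$.
\end{lemma}
\begin{proof}
Choose $\delta>0$ and effective divisors $G^+$, $G^-$ with $K_X+\Delta \pm \delta P \equiv_U G^{\pm}$. Choose $t>0$ so that both pairs $(X,\Delta+tG^{\pm})$ are klt.
Since $\ell_{Y,E}(K_X+\Delta) \ge 0$ and $G^{\pm}_Y \ge 0$, we have
$$ \pm\delta\,\ell_{Y,E}(P) \le \ell_{Y,E}(G^{\pm}) \le \ord_E G^{\pm} \le \frac 1t\, A_{X,\Delta}(E). $$
So we can take $c = 1/(t\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $a$ be the constant of Proposition \ref{noncollapse}. Let $\Psi$ be the set of all forms $\ell_{Y,E}$ where $Y$ is a dominated model and $A_{X,\Delta}(E) \le a$.
Applying Lemma \ref{interior} and (\ref{integral}) to finitely many prime divisors which span $N^1(X/U)$, we see that $\Psi$ is finite.
To each dominated model $Y$ attach the set
$$ \Psi_Y = \{ (\psi,\psi') \in \Psi\times\Psi \mid \psi(h_Y) > \psi'(h_Y) \}. $$

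Let $Y$ and $Y'$ be distinct dominated models. The birational maps between them are not both morphisms, and we may assume that $Y' \dashrightarrow Y$ is not.
Let $y \in Y'$ be the point given by Lemma \ref{separate}. By Proposition \ref{noncollapse} (ii) there is a divisor $E$ with center $y$ and
$$ A_{X,\Delta}(E) \le A_{Y',\Delta_{Y'}}(E) \le a. $$
Thus $\ell_{Y,E}$ and $\ell_{Y',E}$ both belong to $\Psi$. By Lemma \ref{separate},
$$ \ell_{Y,E}(h_Y) > \ell_{Y',E}(h_Y), \qquad \ell_{Y,E}(h_{Y'}) \le \ell_{Y',E}(h_{Y'}). $$
So $\Psi_Y \ne \Psi_{Y'}$. Hence $Y \mapsto \Psi_Y$ is an injective map from the set of dominated models to the finite set of subsets of $\Psi\times\Psi$.
\end{proof}

\end{document}
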